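\documentclass[a4paper,oneside]{amsart}
\usepackage{amssymb,enumitem}
\theoremstyle{plain}
\newtheorem*{thm*}{Theorem}
\newtheorem*{main}{Main Theorem}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{claim}[thm]{Claim}
\newcommand\C{\mathbb{C}}
\newcommand\R{\mathbb{R}}
\newcommand\cc{\mathfrak{c}}
\newcommand\ord{\mathrm{Ord}}
\newcommand\hod{\mathrm{HOD}}
\newcommand\power{\mathcal{P}}
\newcommand\cB{\mathcal{B}}
\newcommand\cC{\mathcal{C}}
\newcommand\cE{\mathcal{E}}
\newcommand\cG{\mathcal{G}}
\newcommand\cH{\mathcal{H}}
\newcommand\mets{\mathord{\upharpoonright}}
\DeclareMathOperator{\ult}{Ult}
\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\crit}{crit}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\hull}{Hull}

\title{The HOD of the Chang model}
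\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{03E45 (Primary) 03E47, 03E55, 03E60 (Secondary)}
\keywords{Chang model, Ordinal definability, Core model, GCH, Generalized constructibility}

\begin{document}
\begin{abstract}
We compute the hereditarily ordinal definable sets of the Chang model $\C=L(\ord^\omega)$. We show that if $V$ is a sufficiently small extender model, then the HOD of $\C$, relative to an enumeration of the reals, is an iterate of $V$; that under large cardinals $\C$ is an elementary extension of the Chang model of such a small model; and that consequently, given a proper class of Woodin limits of Woodin cardinals, $\hod^{\C}$ satisfies the generalized continuum hypothesis.
\end{abstract}
\maketitle

\section{Introduction}

The Chang model $\C$, introduced in \cite{chang}, consists of the sets constructible using the logic $\mathcal L_{\omega_1\omega_1}$. It is the least inner model of ZF containing all countable sequences of ordinals, and it may fail to satisfy choice \cite{kunen}. The ZFC model $\hod^{\C}$ contains both the cofinality-$\omega$ model $C^*$ of Kennedy, Magidor and V\"a\"an\"anen \cite{KMV} and the model $C^2(\omega)$ of \cite{MV}. The programme of \cite{KMV} looks for inner models which are robust under forcing, accommodate large cardinals, and decide questions such as CH. For $\hod^{\C}$ the first two properties are known (see \cite{larson,woodin,GS,KW}):

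\begin{thm*}[Woodin]
Assume there is a proper class of Woodin limits of Woodin cardinals.
\begin{enumerate}
\item Set forcing does not change the theory of $\C$.
\item $\C\vDash\mathrm{AD}^+$, and hence $\hod^{\C}$ has a Woodin cardinal.
\end{enumerate}
\end{thm*}

Our goal is to identify $\hod^{\C}$ and to obtain the third property.

\begin{main}
Assume there is a Woodin cardinal, and let $A:\omega_1\to\R$ be generic for $\mathrm{Col}(\omega_1,\R)$.
\begin{enumerate}
\item $\hod_A^{\C[A]}$ is a fine structural extender model over $A$. It is its own core model.
\item From $\Theta^{\C}$ on, $\hod^{\C}$ has the same cardinals as this model. Its bounded subsets of $\Theta^{\C}$ are those in the HOD of $L(\power(\R))^{\C}$.
\item If $\C\vDash\mathrm{AD}^+$, then $\hod^{\C}\vDash\mathrm{GCH}$.
\end{enumerate}
In particular, if there is a proper class of Woodin limits of Woodin cardinals, then $\hod^{\C}\vDash\mathrm{GCH}$.
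\end{main}

The computations of HOD in models of determinacy \cite{SW,sargsyan,trang} concern models of $V=L(\power(\R))$, and $\C$ is not of this form. Its countable sequences include Prikry sequences at a proper class of cardinals, and a priori these could define new sets at every level, even new reals. This does happen for $C^*$: for a short sequence of measures $\mathcal U$, the $C^*$ of $L[\mathcal U]$ is a Prikry extension of an iterate of $L[\mathcal U]$ (Ya'ar \cite{yaar}; see also Welch \cite{welch}). We show that for $\hod^{\C}$ only the iterate remains. For a single measure this follows from the theorem of Bukovsk\'y and Dehornoy \cite{bukovsky,dehornoy}, as noted in \cite{MV}.

The closest earlier work is Mitchell's \cite{mitchell}. He shows that $K(\R)^{\C}$ is an iterate of $K(\R)$ if no mouse over $\R$ has a top extender of length $\kappa^{+\omega+1}$ and of uncountable cofinality. From an extender of length $\kappa^{+\omega_1}$ he obtains a sharp for $\C$, for a restricted class of formulas. We need results of both kinds with no gap between their hypotheses, and we prove them below. Like Mitchell, we use two ideas of Gitik: recovering an extender from its threads \cite{GM}, and exchanging generators which have the same types of finite order \cite{gitik}.

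In section \ref{sec:mice} we define the \emph{long structures}, which mark the dividing line, and collect some facts about embeddings; in section \ref{sec:ext} we show that if $V$ is an extender model with no long structure, then the core model of $\C$ is an iterate of $V$; in section \ref{sec:hod} we show that this iterate contains all the ordinal definable sets of ordinals of $\C$; in section \ref{sec:refl} we prove that a long structure reflects $\C$ into its lower part; and in section \ref{sec:gch} we prove the Main Theorem.

\section{Mice and embeddings}\label{sec:mice}

Until section \ref{sec:gch} we fix a surjection $A:\omega_1\to\power(\omega)$, and write $\C_A=\C[A]$ and $H_A=\hod_A^{\C_A}$. A model is \emph{$\omega$-closed} if it is closed under the countable sequences of $V$. Cofinalities are those of $V$ unless stated otherwise.

It is convenient to present $\C_A$ by a truth predicate. By recursion on $\alpha$ define the two-sorted structure
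\[
\cc_\alpha=(\alpha,\alpha^\omega;<,\text{evaluation},A,T\mets\alpha),
\]
where $T(\beta,\varphi,x)$ holds iff $x\in\beta^\omega$ codes parameters satisfying $\varphi$ in $\cc_\beta$, and $T\mets\alpha$ is the restriction to $\beta<\alpha$. Let $\cc=\bigcup_\alpha\cc_\alpha$. Naming each set by a level, a formula and parameters gives a uniform interpretation of $\C_A$ in $\cc$. Let $T^*\subseteq\ord$ code the instances of $T$ whose parameters are finitely many ordinals. By reflection, every set of ordinals in $H_A$ is a section of $T^*$. The class $T_0^*$, defined in the same way without $A$, plays this role for $\hod^{\C}$.

A partial map $h$ on the ordinals is \emph{elementary} if it is order preserving, is the identity on $\omega_1+1$, and satisfies $T(\alpha,\varphi,x)\Leftrightarrow T(h(\alpha),\varphi,h\circ x)$ whenever $\alpha$ and the entries of $x$ are in $\dom h$.

All premice are built over $\mathrm{HC}\cup\{A\}$, so they contain all the reals. A \emph{weasel} is an iterable class-size premouse. We write $M|\beta$ for the passive level of $M$ of height $\beta$, and $M\|\beta$ for the level with its top extender. We use Jensen's theory of non-overlapping extenders \cite[Chapter 8]{zeman}, relativized to $A$, through the following facts.

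\begin{enumerate}[label=(M\arabic*)]
\item\label{M1} Iterations are linear, and iterability is determined by countable substructures. Let $E$ be a total extender of $M$ with critical point $\nu$ and index $\beta$, and let $N=\ult(M,E)$. The generators of $E$ are below $\beta$, $N|\beta=M|\beta$, and the total extenders of $N$ on $\nu$ are those of $M$ indexed below $\beta$. We have $E\notin N$, but $E\mets\delta\in N$ if $\delta>\nu$ is a cardinal of $N$ and $E$ has a generator $\geq\delta$.
\item\label{M2} Let $M$ be sound above its cardinal $\mu$, with $\rho_{n+1}(M)\le\mu<\rho_n(M)$. Then $M$ is coded by a subset of $\mu$, namely its $\Sigma_1^{(n)}$ theory in $\mu$ and the standard parameter. This theory is an increasing union of $\cf(\rho_n(M))=\cf(\mu^{+M})$ elements of $M$. Here $\mu^{+M}$ may be the height of $M$.
\item\label{M3} Below $0^{\P}$, the core model $K$ is universal and is unchanged by set forcing. Every universal weasel, and in particular every weasel into which $K$ embeds, is a normal iterate of $K$ without drops. The iteration map is the only elementary embedding of $K$ into it. Likewise, the core embedding of any mouse is a normal iteration map.
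\end{enumerate}

The \emph{product} of a well-ordered sequence of extenders is the extender whose set of generators is the disjoint union of theirs, and whose measures are the Fubini products, with earlier factors quantified first. Its ultrapower embeds into the corresponding linear iterate.

\begin{defn}
A \emph{long structure} is a pair $(S,F)$ such that:
\begin{enumerate}
\item $S$ is an $\omega$-closed passive mouse with largest cardinal $\kappa^{+\omega}$, where $\kappa$ is inaccessible in $S$;
\item $F$ is an extender over $S$ with critical point $\kappa$ and set of generators $S$, and $S$ is the initial segment of $\ult(S,F)$ up to the $\kappa^{+\omega+1}$ of this ultrapower;
\item $(S,F)$ satisfies $\mathrm{ZFC}^-$, including separation and collection for formulas mentioning $F$ and the extender sequence of $S$;
\item the ultrapower of $S|\kappa$ by each power $F^\xi$ is well-founded.
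\end{enumerate}
We say that a model of ZFC is \emph{small} if it has no long structure.
\end{defn}

Clause (4) need only be checked for countable $\xi$. So being a long structure is absolute to $\omega$-closed models.

\begin{lem}\label{lem:long}
Let $P=(J,E)$ be an active mouse with critical point $\nu$, and suppose that the ordinal $\lambda=\nu^{+\omega+1}$ of the ultrapower is at most the height of $P$. Assume that either $\rho_\omega(P)\ge\lambda$ and $\cf\lambda>\omega$, or $(J|\lambda,E\mets\lambda)$ belongs to a mouse in which $\lambda$ is regular. Then there is a long structure of size $\omega_1$.
\end{lem}

\begin{proof}
The structure $B=(J|\lambda,E\mets\lambda)$ satisfies separation. It satisfies collection, since a definable cofinal map from $\nu^{+\omega}$ into $\lambda$ would give a new subset of $\nu^{+\omega}$ by diagonalization. In both cases there are uncountably many $\gamma<\lambda$ with $B|\gamma\prec B$. Let $\langle\gamma_\xi\mid\xi<\omega_1\rangle$ list the first $\omega_1$ of them, and let $X=\hull^B(\omega_1\cup\{\gamma_\xi\mid\xi<\omega_1\})$.

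The sequence $\langle\gamma_\eta\mid\eta<\xi\rangle$ is definable from $B|\gamma_\xi\in X$. So the hull in $B|\gamma_\xi$ of $\omega_1$ and these ordinals is an element of $X$ which has size $\omega_1$ in $X$. Every countable subset of $X$ is contained in such a hull. Since $\mathrm{HC}\subseteq X$, the set $X$ is $\omega$-closed, and its collapse is a long structure.
\end{proof}

By the lemma and \ref{M1}, in a small universe the generators of an extender on the sequence of a mouse are below the $\nu^{+\omega+1}$ of its ultrapower. Hence no extender overlaps an inaccessible cardinal of its level, and \ref{M3} applies.

We turn to embeddings of the universe. In the rest of this section, an extender is any directed system of ultrafilters with a well-founded ultrapower. An inner model $N$ is \emph{closed modulo measures on $\gamma$} if for every countably complete ultrafilter $U$ on $\gamma$, every $f:\gamma\to\ord$ agrees $U$-almost everywhere with a function in $N$. The next lemma is essentially due to Kunen \cite{kunen}.

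\begin{lem}\label{lem:kunen}
\begin{enumerate}
\item Let $\kappa$ be inaccessible, and let $k:N\to N'$ be elementary with $\crit k\geq\kappa$. Suppose that $N,N'\supseteq V_\kappa$ are closed modulo measures on all $\gamma<\kappa$. Then $s(k\mets\ord)=k\mets\ord$ for every embedding $s$ given by an extender in $V_\kappa$.
\item Let $s_n$, $n<\omega$, be extender embeddings, with the extender of $s_n$ in $V_{\crit s_{n+1}}$. Then no ordinal is moved by all the $s_n$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Represent an ordinal as $[f,a]$ in the ultrapower giving $s$, with $f\in N$. By closure, $N$ and $N'$ compute such values correctly. So $k([f,a])=[k\circ f,a]=s(k)([f,a])$.

(2) We first show that $s(t)(\alpha)\ge t(\alpha)$ if the extender of $s$ is in $V_{\crit t}$. Let $[f,a]<t(\alpha)$, and let $U_a$ be the measure of $t$ at $a$. By completeness there is a fixed $b$ such that $f(u)=s(g_u)(b)$ for almost all $u$ and suitable functions $g_u$. Put $f'(w)=s(g)_w(b)$, so that $f'\circ s=f$ almost everywhere. By completeness again, $Y\in s(U_a)$ iff $s^{-1}[Y]\in U_a$. Hence $[f,a]\mapsto[f',s(a)]$ embeds $t(\alpha)$ into $s(t)(\alpha)$.

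If all the $s_n$ moved $\alpha$, then so would each step $(s_0\circ\dots\circ s_{n-1})(s_n)$ of an internal linear iteration of $V$. The direct limit of this iteration would be ill-founded, which is impossible.
\end{proof}

Call a relation $R$ on the ordinals \emph{$\kappa$-invariant} if there is $\gamma<\kappa$ such that $s(R)=R$ whenever $s$ is given by an extender in $V_\kappa$ and $\crit s>\gamma$. By lemma \ref{lem:kunen}, single ordinals are $\kappa$-invariant, and so are the maps in (1). Suppose that $j:V\to N$ has critical point $\kappa$, $N$ is closed modulo measures on $\kappa$, and $s$ is given by an extender in $V_{j(\kappa)}^N$ consisting of $\kappa$-complete measures on $\kappa$. The elementarity of $j$ gives
\begin{equation}\label{eq:absorb}
s(j(R))=j(R)\ \text{ for $\kappa$-invariant }R,\qquad s\circ j=j\ \text{ on }\ord.
\end{equation}

\begin{lem}\label{lem:limit}
Let $\langle E_\xi\mid\xi<\theta\rangle$ be short extenders with critical point $\kappa$ and embeddings $j_\xi:V\to N_\xi$, where $\cf\theta>\omega$. Suppose that for all $\xi$ in a cofinal set $I\subseteq\theta$, the model $N_\xi$ is $\omega$-closed, is closed modulo measures on $\kappa$, and contains a copy of $\langle E_\zeta\mid\zeta<\xi\rangle$ of rank below $j_\xi(\kappa)$. Let $e$ be the restriction to $\ord$ of the embedding given by $\prod_{\xi<\theta}E_\xi$.

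Then the maps $k_{\xi\zeta}=j_\xi(j_\zeta\mets\ord)$, for $\xi<\zeta$ in $I$, form a directed system. Its limit is $\ord$, and its limit maps $e_\xi$ satisfy $e=e_\xi\circ j_\xi$. All these maps are elementary embeddings of $\cc$ into itself.
\end{lem}

\begin{proof}
For an interval $D$ let $s_D$ be the embedding given by $\prod_{\xi\in D}E_\xi$. For $\xi\in I$ we have $s_{[0,\xi]}=s_{[0,\xi)}\circ j_\xi$ by closure. So by \eqref{eq:absorb}, $s_{[0,\xi]}$ agrees with $j_\xi$ on ordinals and on $\kappa$-invariant relations. In the same way $s_{(\xi,\zeta]}$ agrees with $j_\zeta$ on ordinals, for $\zeta\in I$.

Consider the natural map from the target of $s_{[0,\xi]}$ to that of $s_{[0,\zeta]}$. By inclusion of the sets of generators, on ordinals it is at least $s_{[0,\xi]}(j_\zeta)$ and at most $s_{[0,\xi]}(s_{(\xi,\zeta]})$. Both bounds equal $k_{\xi\zeta}$. This proves the assertions about the limit.

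Each $j_\xi$ and $k_{\xi\zeta}$ comes from an elementary embedding between $\omega$-closed inner models, and so is elementary on $\cc$. Every countable set of ordinals lies in the range of some $e_\xi$. Hence the direct limit of the copies of $\cc$ has all countable sequences, and by the recursion defining $T$ it is $\cc$.
\end{proof}

\section{Extenders in the Chang model}\label{sec:ext}

In this section and the next we assume that \emph{$V$ is a small weasel}. Then $V=K$: by \ref{M3}, $V$ is an iterate of $K$, and the first extender used in a nontrivial iteration would not belong to the final model. Let
\[
K'=K^{H_A}.
\]
By Vop\v enka's theorem every set of ordinals $z\in\C_A$ is generic over $H_A$. So $K'$ is also the core model of $H_A[z]$.

\begin{thm}\label{thm:iterate}
$K'$ is a normal iterate of $K$ without drops.
\end{thm}

Call $M$ \emph{$\mu$-generated} if either it is a mouse which is sound above $\mu$ and has $\rho_\omega(M)\le\mu$, or there is an iteration map $i:K\to M$ with $M=\hull^M(\mu\cup\ran i)$. In the second case every countable subset of $M$ is covered by a set $\{i(f_n)(a)\mid n<\omega,\ a\in\mu^{<\omega}\}$, which belongs to $M$. In particular, the regular cardinals of $M$ above $\mu$ then have uncountable cofinality.

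\begin{lem}\label{lem:countable}
Let $M,\mu,n$ be as in \ref{M2}, with $\power(\mu)\cap M\subseteq\C_A$. If $\cf(\mu^{+M})=\omega$, or if $\rho_{n+1}(M)=\mu$ and $\cf\mu=\omega$, then $M\in\C_A$.
\end{lem}

\begin{proof}
The theory coding $M$ is a countable union of members of $\power(\mu)\cap M$.
\end{proof}

\begin{lem}\label{lem:max}
Let $M$ be $\mu$-generated. Let $G$ be an extender on the sequence of some mouse, with critical point $\mu$, which measures exactly the subsets of $\mu$ in $M$. If $\ult(M,G)$ is iterable, then $G$ is on the sequence of $M$. The same holds for $M=K'$, provided that $G\in\C_A$.
\end{lem}

\begin{proof}
Suppose first that $M$ is a set. Then $M$ and $\ult(M,G)$ agree below $\mu^+$, and both define the theory coding $M$, which belongs to neither. So they have a common iterate without drops, by iterations above $\mu$, and hence the same projecta $\leq\mu$. Since $i_G$ preserves solidity witnesses, it preserves the standard parameter. Thus the two mice have the same core, and $i_G$ commutes with the core embeddings.

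In both cases, by \ref{M3}, the composition of $i_G$ with the canonical embedding of the core, or of $K$, is a normal iteration map. The part of this iteration with critical points below $\mu$ ends in the collapse of the hull of $\mu$ and the range, which is $M$. So $i_G$ is an iteration map. The generators of $G$ lie below the next inaccessible of the ultrapower, so this iteration has a single step, and its extender is $G$. For $K'$, argue in $H_A[z]$, where $z$ codes $G$.
\end{proof}

\begin{lem}\label{lem:still}
$K'$ does not move in its comparison with $K$.
\end{lem}

\begin{proof}
Since $K$ is universal, the $K'$ side does not drop. Suppose that $G$ is the first extender used on that side, and let $\mu=\crit G$. Consider the model on the $K$ side at the first stage at which either side uses a critical point $\geq\mu$. Let $M$ be its longest initial segment having the same subsets of $\mu$ as $K'$. Then $M$ is $\mu$-generated. It suffices to show that $\ult(M,G)$ is iterable. For then, by lemma \ref{lem:max}, the two sides already agree through the index of $G$, and $G$ is never used.

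If $M$ is a set, then $\cf(\mu^{+M})>\omega$. Otherwise $M\in H_A[z]$ for some $z$, by lemma \ref{lem:countable}. As $K'$ is universal there, comparing $M$ with $K'$ above $\mu$ would put the theory coding $M$ into $K'$, and hence into $M$.

Let $B$ be the reduct of $M$ from which the ultrapower is formed, or an arbitrarily long initial segment if $M$ is a weasel. Any countably many members of $B$ lie in the range of a $\Sigma_0$ embedding $\bar B\to B$ which is the identity on $\mu+1$, with $\bar B\in M|\mu^{+M}$. If $M$ is a set this follows from \ref{M2} and the previous paragraph, and if it is a weasel it follows from the covering property above.

So any countable $Y\prec\ult(B,G)$ embeds into $i_G(\bar B)$ for some such $\bar B$, where $i_G$ is now the ultrapower map of $K'$. The isomorphism type of $Y$ is coded by a real, and all reals are in $K'$. By absoluteness there is such an embedding in $\ult(K',G)$. By elementarity $Y$ embeds into $\bar B$, and hence into $B$. Thus $\ult(M,G)$ is well-founded and iterable.
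\end{proof}

Let $\langle M_\xi,E_\xi,i_{\xi\zeta}\rangle$ be the $K$ side of the comparison. Fix a stage after all the drops, and write $M=M_\xi$ and $E=E_\xi$. Let $\nu$ and $\beta$ be the critical point and the index of $E$, and let $P=(J,E)=M\|\beta$. So $M$ is $\nu$-generated and $J=K'|\beta$. Until the end of the section the cardinals $\nu^{+l}$ and $|\beta|$ are those of $\ult(M,E)$. Put $\tau=\min(|\beta|,\nu^{+\omega})$.

\begin{lem}\label{lem:shape}
$E\notin\C_A$. Moreover:
\begin{enumerate}
\item if $\mu=\nu^{+l}<\beta$, where $l\le\omega$, then $\cf(\mu^{+P})>\omega$;
\item $\rho_\omega(P)\le\tau$, so $P$ is coded by a theory with parameters from $\tau$ and a finite set;
\item if $\tau=\nu^{+\omega}$, then neither $\beta$ nor any projectum of $P$ equals $\tau$.
\end{enumerate}
\end{lem}

\begin{proof}
Copy the rest of the iteration by the map $i_E:M\to\ult(M,E)$. The copy maps agree with $i_E$ on $\power(\nu)\cap M$. So they induce embeddings of arbitrarily long initial segments of $\ult(K',E)$ into mice, and $\ult(K',E)$ is iterable. Since $E$ is not on the sequence of $K'$, lemma \ref{lem:max} gives $E\notin\C_A$.

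(1) Suppose that some level of $M$ from $P$ on projects to $\mu$ or below. The first such level has the same subsets of $\mu$ as $P$, and it is not in $\C_A$. Now apply lemma \ref{lem:countable}. If there is no such level, then $M$ is a weasel and $\mu^{+P}$ is regular in it, so again the cofinality is uncountable.

(2) If $\beta\geq\nu^{+\omega+1}$, use (1), lemma \ref{lem:long} and smallness. Otherwise the ultrapower has a surjection from $\tau$ onto $\beta$. So $E$ is generated by $\tau$ and a finite set, and is coded by a subset of $\tau$ which is definable over $P$ and is not in $J$. In both cases $P$ is sound above $\tau$.

(3) Otherwise the theory coding $P$ is the union of countably many bounded pieces, each of which is in $\ult(M,E)$, and so in $K'$.
\end{proof}

The following is our version of Gitik's argument (cf.\ \cite{GM} and \cite[\S2]{mitchell}). It recovers the theory of $P$, and not only the measures of $E$.

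\begin{lem}\label{lem:threads}
There is no sequence of embeddings $h_n:P_n=(J_n,E_n)\to P$, each fully elementary or an iteration map, such that:
\begin{enumerate}
\item $\nu_n=\crit h_n$ is sent to $\nu$, and the ranges of the $h_n$ increase and exhaust $P$;
\item each $J_n$ is an initial segment of $K'$;
\item $X\in(E_n)_a$ iff $a\in h_n(X)$, for all appropriate $a,X\in J_n$.
\end{enumerate}
\end{lem}

\begin{proof}
Given such a sequence, we show that $P\in\C_A$. The sequence of the $J_n$ is in $\C_A$. ``Almost all'' means all but finitely many. For finite $l$ with $\nu^{+l}\le\tau$, let $R_l$ be the set of pairs $(x,y)$ of sequences of ordinals below $\beta$ such that $h_n(x(n))=y(n)<\nu^{+l}$ for almost all $n$.

We show by induction that $R_l\in\C_A$. The set $R_0$ is defined from $\langle\nu_n\mid n<\omega\rangle$. A sequence $y$ of ordinals below $\nu^{+l+1}$ is in $\ran R_{l+1}$ iff there are $f\in J$ and $z\in\ran R_l$ with $y(n)=f(z(n))$ for almost all $n$. Indeed, $y$ is bounded in $\nu^{+l+1}$ by lemma \ref{lem:shape}(1), so we may take for $f$ a surjection from $\nu^{+l}$ onto a bound; and any $f\in J$ is in almost all the ranges. For such a $y$, let $Y_n$ be the $y(n)$th subset of $\nu^{+l}$ in $J$. Given $x$, let $X_n$ be the $x(n)$th subset of the corresponding cardinal of $J_n$. Then $(x,y)\in R_{l+1}$ iff for every $(u,v)\in R_l$,
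\[
u(n)\in X_n\iff v(n)\in Y_n\quad\text{for almost all }n.
\]
So $R_{l+1}\in\C_A$.

For a formula $\varphi$ and sequences $\vec x$ in $\prod_nJ_n$, let $t_\varphi(\vec x)$ be the set $\{n\mid P_n\vDash\varphi(\vec x(n))\}$ modulo finite. Each function $t_\varphi$ is in $\C_A$. For atomic formulas mentioning $E_n$ this follows from (3), using $R_1$. For the quantifier step, $t_{\exists w\psi}(\vec x)$ is the largest of the values $t_\psi(\vec x,w)$.

Let $p$ be the finite set from lemma \ref{lem:shape}(2). The sequence of its preimages is in $\C_A$, and the sequences of preimages of ordinals below $\tau$ are given by the $R_l$. So the theory coding $P$ can be computed in $\C_A$ from countably many of its elements. This contradicts $E\notin\C_A$.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:iterate}]
Otherwise, by lemma \ref{lem:still}, the $K$ side has length $\ord$ and moves some ordinal out of the universe. For a sufficiently large regular $\theta$, pressing down gives a stationary set $D\subseteq\theta$ of stages of cofinality $\omega$, after all the drops, such that $\crit E_\xi=\xi$ and $i_{\xi\zeta}(E_\xi)=E_\zeta$ for $\xi<\zeta$ in $D$. For top extenders this means that both are top extenders. Take $\nu\in D$ which is the supremum of an increasing sequence $\nu_n\in D$. The maps $i_{\nu_n\nu}$, restricted to the active levels of these extenders, contradict lemma \ref{lem:threads}.
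\end{proof}

\section{The HOD of the Chang model of a small weasel}\label{sec:hod}

Let $\pi:K\to K'$ be the iteration map.

\begin{thm}\label{thm:hod}
If $V$ is a small weasel, then $H_A=K'$. Moreover, $T_0^*$ is definable over $K'$ from its extender sequence, without reference to $A$.
\end{thm}

The main step is to show that every ordinal definable in $\C_A$ from $A$ is in the range of $\pi$. We do this by finding enough elementary embeddings of $\cc$ to move all the other ordinals.

Call a total extender $E$ of $K$ with critical point $\gamma$ \emph{steady} if $\ult(K,E)$ is $\omega$-closed and closed modulo measures on $\gamma$. The first extender on a measurable $\gamma$ is a normal measure, and so is steady. Let $\cE_\gamma$ consist of the ultrapower maps of the steady extenders on $\gamma$. If the indices of these have no countable cofinal subset, we also put in $\cE_\gamma$ the map $e$ of lemma \ref{lem:limit}. Here the product is taken over all the extenders on $\gamma$ indexed below the supremum of the steady ones, and $I$ picks out the steady ones.

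Let $\cE=\bigcup_\gamma\cE_\gamma$, and let $\Gamma$ be the class of ordinals fixed by all members of $\cE$. Each $g\in\cE$ is an elementary embedding of $\cc$. So it fixes all definable ordinals, is continuous at cofinality $\omega$, and acts as an elementary embedding of $K'$ into itself. By \ref{M3}, $g\circ\pi=\pi$. Thus $\pi[\ord]\subseteq\Gamma$.

\begin{lem}\label{lem:fixed}
Let $\gamma$ be measurable. Then $\Gamma\cap\gamma$ is unbounded in $\gamma$. The ordinal $\gamma^*=\min(\Gamma\setminus\gamma)$ is the supremum of an increasing sequence $g_n(\gamma)$, where each $g_n$ is a finite composition of members of $\cE$ with critical points $\leq\gamma$.
\end{lem}

\begin{proof}
Let $O$ be the set of images of an ordinal $\eta\leq\gamma$ under finite compositions of members of $\cE$. It lies below every measurable greater than $\eta$. By \eqref{eq:absorb}, each $\cE_\mu$ has a countable subset which is cofinal in the pointwise order. By lemma \ref{lem:kunen}(2), each ordinal is moved by members of $\cE_\mu$ for only finitely many $\mu$. Closing off in $\omega$ steps, we get a countable cofinal subset of $O$. By continuity $\sup O\in\Gamma$, and clearly it is the least member of $\Gamma\setminus\eta$. For $\eta=\gamma$ the supremum is not attained, since $g(g(\gamma))=g(\gamma)$ implies $g(\gamma)=\gamma$.
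\end{proof}

\begin{lem}\label{lem:range}
$\Gamma=\pi[\ord]$.
\end{lem}

\begin{proof}
Suppose that $\alpha$ is the least member of $\Gamma\setminus\pi[\ord]$, and let $\gamma$ be such that $\pi[\gamma]=\Gamma\cap\alpha$. So $\alpha<\pi(\gamma)$. For $f:\gamma\to\gamma$ regressive, $\pi(f)(\alpha)\in\Gamma\cap\alpha$. Hence $\{X\mid\alpha\in\pi(X)\}$ is a normal measure on $\gamma$. By lemma \ref{lem:fixed} we have $\pi[\gamma]=\Gamma\cap\gamma$ and $\alpha=\gamma^*$. For the same reason, $\pi(\mu)=\mu^*$ has cofinality $\omega$ for each measurable $\mu<\gamma$.

Put $\cH_\rho=\hull^{K'}(\rho\cup\ran\pi)$. The ordinal $\gamma$ is inaccessible in $K'$ and closed under $\pi(f)$ for every $f:\gamma^{<\omega}\to\gamma$. The same is then true of each $g_n(\gamma)$. So $\cH_\alpha\cap\pi(\gamma)=\alpha$, and the extenders of the iteration with critical points below $\alpha$ have their generators below $\alpha$. It follows that the collapse $M$ of $\cH_\alpha$ is a model of the iteration, that the map $i:K\to M$ sends $\gamma$ to $\alpha$, and that the next extender $E$ has critical point $\alpha$. Let $P$ be the active level of $E$. For $\gamma\le\nu<\alpha$ let
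\[
X_\nu=P\cap\hull^M(\nu\cup\ran i),
\]
and let $h_\nu:P_\nu\to X_\nu$ invert the transitive collapse. We will contradict lemma \ref{lem:threads} using these maps.

\begin{claim}\label{cl:act}
Every $g\in\cE$ with critical point $\le\gamma$ induces elementary embeddings $M\to M$ and $P_\nu\to P_{g(\nu)}$. They agree with $g$ on ordinals and commute with the collapsing maps. The first fixes $P$ and every member of $\ran i$.
\end{claim}

\begin{proof}
First let $g:K\to N$ be a composition of one or two steady ultrapowers with critical points $\le\gamma$. Since $N$ is $\omega$-closed, $\pi^N=g(\pi)$ maps $N$ into $K'$, and $\pi^N\circ g=\pi$. By elementarity $\pi^N$ maps $g(\gamma)$ into itself, and $N=\hull^N(g(\gamma)\cup\ran g)$. Therefore
\[
\ran\pi\subseteq\ran\pi^N\subseteq\cH_{g(\gamma)},
\]
and so $g(\cH_\rho)=\cH_{g(\rho)}$ for all $\rho\geq\gamma$. The objects in the claim are defined from $K'$, $\cH_\alpha$ and $\cH_\nu$; in particular $P$ is the least disagreement between $M$ and $K'$. As $g(\alpha)=\alpha$, the claim holds for $g$.

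Now consider a limit map $e$. By the case of two ultrapowers, $k_{\xi\zeta}$ carries the objects attached to $j_\xi(\nu)$ to those attached to $j_\zeta(\nu)$. Each $e_\xi$ is elementary on $K'$ and fixes $\alpha$ and every member of $\ran\pi$. So $x\in\cH_\rho$ iff $e_\xi(x)\in\cH_{e_\xi(\rho)}$. Hence the direct limit of the structures $(K',\cH_\alpha,\cH_{j_\xi(\nu)})$ is $(K',\cH_\alpha,\cH_{e(\nu)})$. The direct limits of the collapsing maps are isomorphisms onto transitive structures, so they are the collapsing maps of the limit. This gives the claim for $e$.
\end{proof}

Write $P=i(f)(a)$, where $a<\alpha$ is least possible for the given $f$. By the claim $a\in\Gamma\cap\alpha\subseteq\ran i$. So $P=i(\bar P)$ for an active level $\bar P=(\bar J,\bar E)$ of $K$, where $\bar E$ is a total extender on $\gamma$. In particular $X_\nu\prec P$. Let $j:K\to N$ be the ultrapower by $\bar E$.

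\begin{claim}
$\bar E$ is steady.
\end{claim}

\begin{proof}
Compute the cardinals $\gamma^{+l}$ in $N$. Let $\bar\beta$ be the index of $\bar E$, and let $\delta=(\gamma^{+l})^{+\bar P}$, where $l\le\omega$ and $\gamma^{+l}<\bar\beta$. By lemma \ref{lem:shape}(1), $\cf i(\delta)>\omega$. But $\cf i(\mu)=\omega$ for every measurable $\mu\le\gamma$, and there is no measurable in $(\gamma,\bar\beta]$. So $\cf\delta$ is uncountable and not measurable.

Ultrapower maps of $K$ are iteration maps, and so are continuous at $\delta$. Thus every function from $\gamma$ into $\delta$ is bounded modulo any countably complete ultrafilter. Every countable subset of $\delta$ is bounded as well.

It suffices to check the two closure properties for sequences of generators. Using surjections in $N$, the previous paragraph gives them by induction for sequences below each $\gamma^{+l}\le\bar\beta$ with $l$ finite.

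Suppose that $\gamma^{+\omega}\le\bar\beta$. Closure modulo measures passes to $\gamma^{+\omega}$ by countable completeness. By lemma \ref{lem:shape} there is $n$ with $\rho_{n+1}(\bar P)<\gamma^{+\omega}<\rho_n(\bar P)$, and $\cf\rho_n(\bar P)>\omega$. By soundness, each countable subset of $\gamma^{+\omega}$ lies in the hull of $\rho_{n+1}(\bar P)$ and the standard parameter, taken in a proper initial segment of the $n$th reduct. So it is covered by a set in $\bar J$ which has size less than $\gamma^{+\omega}$ there, and hence it is in $N$. If $\gamma^{+\omega+1}\leq\bar\beta$, one more boundedness step takes us to $\gamma^{+\omega+1}$.

Finally, the generators of $\bar E$ lie below $\min(\bar\beta,\gamma^{+\omega+1})$, and in $N$ this ordinal is equinumerous with one of the cardinals just considered.
\end{proof}

Call $\nu\in[\gamma,\alpha)$ \emph{suitable} if $X_\nu\cap\alpha=\nu$ and $h_\nu$ satisfies clauses (2) and (3) of lemma \ref{lem:threads}.

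\begin{claim}
$\nu=\pi^N(\gamma)$ is suitable.
\end{claim}

\begin{proof}
We have $\gamma\le\nu<j(\gamma)<\alpha$. For $X\subseteq\gamma$,
\[
\pi^N(X)=\pi^N(j(X))\cap\nu=\pi(X)\cap\nu=i(X)\cap\nu.
\]
So $\pi^N(f)(b)\mapsto i(f)(b)$, for $b<\nu$ and $f:\gamma\to\bar J$ in $N$, is a well-defined embedding. Its domain is $\pi^N(\bar J)$, because $\bar J$ has no measurable above $\gamma$. This is an initial segment of $K'$. Its range is $X_\nu$, because $N$ is closed modulo the measure $\{X\mid b\in i(X)\}$. Thus the embedding is $h_\nu$, it is the identity on $\nu$, and it sends $\nu$ to $\alpha$.

Let $a=\pi^N(f)(b)$ be a generator and let $X=\pi^N(f')(b)$. Put
\[
Z=\{u<\gamma\mid f'(u)\in\bar E_{f(u)}\}=\{u<\gamma\mid f(u)\in j(f')(u)\}.
\]
Then $X$ belongs to the measure of $P_\nu$ at $a$ iff $b\in i(Z)$, iff $b\in\pi^N(Z)$, iff $a\in\pi(f')(b)$. Since $a$ is below $\alpha$, the last statement says that $a\in i(f')(b)=h_\nu(X)$.
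\end{proof}

By claim \ref{cl:act} and its proof, each $g_n(\nu)$ is suitable: an ultrapower map preserves suitability by elementarity, and the three requirements pass to the direct limits. These ordinals are cofinal in $\alpha$, so the sets $X_{g_n(\nu)}$ exhaust $P$. An increasing subsequence of them contradicts lemma \ref{lem:threads}.
\end{proof}

The last step is analogous to the use of the map $\alpha\mapsto\alpha^*$ in \cite{SW}.

\begin{proof}[Proof of theorem \ref{thm:hod}]
Let $\psi(\xi)$ be the formula ``the $\xi$th member of $\Gamma$ is in $T^*$''. By lemma \ref{lem:range} and the elementarity of $\pi$, the equivalence
\[
\xi\in T^*\iff K'\vDash\psi(\xi)
\]
holds for all $\xi\in\ran\pi$. The least ordinal for which it failed would be definable in $\C_A$ from $A$. It would then belong to $\Gamma$, and hence to $\ran\pi$. So the equivalence always holds. Therefore $T^*$ is a class of $K'$, and $H_A\subseteq K'$. The same argument applies to $T_0^*$, and neither $T_0^*$ nor $\Gamma$ refers to $A$.
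\end{proof}

\section{Reflecting the Chang model into a long structure}\label{sec:refl}

We now drop the assumptions on $V$, apart from the existence of $A$.

\begin{thm}\label{thm:refl}
Let $(S,F)$ be a long structure with critical point $\kappa$, and let $W=S|\kappa$. Then $\cc_\kappa\prec\cc$. Hence $(\C_A)^W\prec\C_A$.
\end{thm}

We will show that an iteration of $F$ of any successor length looks like a single step, as far as $\cc$ is concerned. The idea is to replace the earlier steps by pieces of $F$ which belong to $S$. By \eqref{eq:absorb}, the last step then absorbs them.

A \emph{fragment} is an extender $F\mets X$, where $X\in S$ includes $V_{\kappa+1}^S$ and is closed under $\kappa^+$-sequences in $S$. Fragments belong to $S$. A \emph{system} is a product of copies of $F$ and of fragments, along a well-order. A \emph{chain} is a product of fragments of length at most $\omega$. For a system $\cG$, or its restriction to a set of generators, put
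\[
Q_\cG=\ult(W,\cG\times F^\omega),
\]
using functions in $S$. Write $Q=Q_\varnothing$. We record some properties of these models.

\begin{itemize}[leftmargin=*]
\item $Q$ is the union of the elementary chain of its rank initial segments $W_m=\ult(W,F^m)$. Each $W_m$ is an $\omega$-closed model of ZFC which is interpretable in $(S,F)$, and $S$ is an initial segment of $W_1$. In this section a \emph{class} is a subset of $Q$ whose intersection with each $W_m$ is definable in $(S,F)$. By collection, a class which is a function from $W$ into some $W_m$ belongs to $Q$.
\item $Q_\cG$ is the ultrapower of $Q$ by $\cG$. Let $i_\cG$ be the embedding. Each class $R$ has an image $R^\cG$. \L o\'s's theorem holds for bounded formulas about classes, and for countable Boolean combinations of these. Lemmas \ref{lem:kunen} and \ref{lem:limit} and equation \eqref{eq:absorb} hold in $Q$, for classes in this sense, with the same proofs.
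\item $Q_{\cG\times F}=Q_\cG$. In particular $j=i_F$ is a class embedding $Q\to Q$. If $\cC$ is a chain, then $Q_\cC$ is an inner model of $Q$, closed modulo measures on $\kappa$.
\item If $\cG$ is $F$ or a chain, then $R^{\cB\times\cG}=(R^\cG)^\cB$. This is because a $\kappa$-sequence of generators of one factor is coded by a single generator, and the measures are countably complete.
\end{itemize}

\emph{Invariant} will mean $\kappa$-invariant class. By lemma \ref{lem:kunen}(1), the restrictions to the ordinals of $j$, of the maps $i_\cC$, and of the factor maps from ultrapowers by single measures are invariant. So are their ranges, inverses and compositions. If $R$ is invariant, then so are $R^F$ and $R^\cC$, by elementarity.

An element of $Q_\cG$ is \emph{supported} by a set $D$ of generators if it has the form $[f,a]$ with $a\in D^{<\omega}$. A set of ordinals is \emph{$\cG$-small} if some countable $D$ supports all of its members. For $b\in S$ let $Y_b$ be the set of ordinals $j(f)(b)$, $f\in Q$. It is invariant, and the $F$-small sets are the subsets of the sets $Y_b$.

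A map $h$ from ordinals of $Q_\cG$ to ordinals of $Q_{\cG'}$ is \emph{coded} if it is a countable union of sets $\{([f,a],[f',a'])\mid(f,f')\in R\}$, where $a,a'$ are fixed and $R$ is a class. Its domain and range are then small. For any $\cB$, the elements of $Q_{\cB\times\cG}$ are represented over $\cB$ by functions $u\mapsto[f_u,a]$. Applying $h$ pointwise defines a partial map $h^\cB$ from $Q_{\cB\times\cG}$ to $Q_{\cB\times\cG'}$.

\begin{defn}
A system $\cB$ is \emph{good} if $r^\cB$ is elementary for every invariant elementary partial map $r$. A \emph{position} $h:\cG\to\cG'$ is a coded map such that:
\begin{enumerate}[label=(P\arabic*)]
\item\label{P1} $h\circ i_\cG=i_{\cG'}$ on the ordinals of $Q$;
\item\label{P2} for every invariant partial function $r$ and $\xi\in\dom h$, $r^\cG(\xi)$ is defined iff $r^{\cG'}(h(\xi))$ is defined, and then $h$ sends the former to the latter;
\item\label{P3} $h^\cB$ is elementary for every good $\cB$.
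\end{enumerate}
Every position is a \emph{$0$-position}. A position is a \emph{$(k+1)$-position} if for every small set on either side, it extends to a $k$-position whose domain, respectively range, includes that set. We write $\cG\equiv_k\cG'$ if there is a $k$-position, and $\cG\equiv\cG'$ if this holds for all $k$.
\end{defn}

Inverses and compositions of $k$-positions are $k$-positions, so $\equiv_k$ is an equivalence relation. The empty system is good.

\begin{lem}\label{lem:good}
Suppose that $\cB$ is good and $\cG\equiv_1F$. Then $\cB\times\cG$ is good, and the natural map $Q_\cB\to Q_{\cB\times\cG}$ is elementary on ordinals.
\end{lem}

\begin{proof}
$Q$ computes $T$ correctly. So $j$ is elementary, and if $r$ is invariant and elementary then so is $r^F$. This gives the lemma for $\cG=F$. In general, any countable set of ordinals of $Q_{\cB\times\cG}$ lies in $\dom h^\cB$ for some position $h:\cG\to F$. By \ref{P1}--\ref{P3} both assertions transfer along $h^\cB$.
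\end{proof}

\begin{lem}\label{lem:moves}
\begin{enumerate}
\item Let $h:\cG\to\cG'$ be a $k$-position and let $\cB\equiv_1F$. For any countable set $D$ of generators of $\cB$, the restriction of $h^\cB$ to the ordinals supported by $D$ and the generators of $\cG$ is a $k$-position $\cB\times\cG\to\cB\times\cG'$.
\item If $h:\cG\to\cG'$ is a $k$-position, then $h\mets Y_b^\cG$ is a $k$-position $\cG\times F\to\cG'\times F$.
\item If $\cC$ is a chain, then $\cC\times F$ and $F$ have the same small sets. The identity on $Y_c$ is a $k$-position between them, for every $c$ and $k$.
\item For every $k$ there is $m$ such that $F\mets X\equiv_kF$ for every fragment with $V_{\kappa+m}^S\subseteq X\prec_{\Sigma_m}(S,F)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) and (2) are proved by induction on $k$, extending $h$ and enlarging $D$ or $b$. In (1), \ref{P3} follows from lemma \ref{lem:good}. In (2), we apply \ref{P2} for $h$ to the functions $r^F$ and to the identity on $Y_b$.

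(3) $Q_{\cC\times F}$ is the ultrapower of $Q_F$ by $\cC$. An ordinal supported by a countable $D$ in $\cC$ and by $b$ in $F$ is definable in $Q$ from a member of $\ran j$ and from a code $c$ for $\cC$, $b$ and an enumeration of $D$. So it is in $Y_c$.

Conversely, suppose that $c$ codes $\cC$. Every member of $Y_c$ has a representation $[g,a]$ over $\cC$ with $g,a\in\hull^Q(\ran j\cup\{c\})$. The generators of a factor $F\mets X$ of $\cC$ which lie in this hull are enumerated by a partial function $f\mapsto j(f)(c)$ on $V^S_{\kappa+1}$. This function is an element $d$ of $X$, and each of its values has the form $j(f')(d)$. Taking one such $d$ for each factor, together with $c$, we get a countable support for $Y_c$ in $\cC\times F$.

So the small sets are the same. Properties \ref{P1} and \ref{P2} are \eqref{eq:absorb}, and \ref{P3} is trivial.

(4) Let $t_0(b)$ be the measure of $F$ at $b$, and let $t_{n+1}(b)=\{t_n(\langle b,c\rangle)\mid c\in S\}$. By separation, each $t_n$ is a definable function into some $V^S_{\kappa+m}$. For $m$ large, $n<k$ and $b\in X$, every member of $t_{n+1}(b)$ is realized by some $c\in X$.

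If $b\in X$ and $t_0(b)=t_0(b')$, consider the map $[f,b]_{F\mets X}\mapsto[f,b']_F$. It is obtained from two factor maps between models which are closed under bounded countable sequences. So it is invariant and elementary, and hence it is a position. By induction on $n\le k$, it is an $n$-position if $t_n(b)=t_n(b')$.
\end{proof}

Fragments as in (4) exist, by reflection in $(S,F)$. They can be chosen to contain any given element, and to have a size $\kappa^{+m'}$ with $m'$ finite and depending only on $k$.

\begin{lem}\label{lem:omega}
Suppose that $\cG_n\equiv F$ for every $n<\omega$. Then $(\prod_n\cG_n)\times F\equiv F$.
\end{lem}

\begin{proof}
Fix $k$, and choose fragments $E_n\equiv_{k+n}\cG_n$. Let $\cG=\prod_n\cG_n$, let $\cC_n=\prod_{m\geq n}E_m$, and let $t_n$ be $i_{\cC_n}$ on ordinals. So $t_n=i_{E_n}\circ t_{n+1}$. By lemma \ref{lem:moves}(2) and (3), it suffices to show that $\cG\equiv_k\cC_0$.

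Fix a good $\cB$. Put $\cB_n=\cB\times\prod_{m<n}\cG_m$, which is good by lemma \ref{lem:good}. The model $Q_{\cB\times\cG}$ is the direct limit of the $Q_{\cB_n}$, with limit maps $\sigma_n$. Suppose we are given positions $h_n:\cG_n\to E_n$ for $n\geq n_0$. The map $\hat h_n=h_n^{\cB_n}$ is elementary. It sends ordinals of $Q_{\cB_{n+1}}$ to ordinals of $Q_{\cB_n\times E_n}$, which is an inner model of $Q_{\cB_n}$.

A \emph{descent} of an ordinal $\xi$ of $Q_{\cB\times\cG}$ is a sequence $\langle\xi_n\mid n\geq n_0\rangle$ such that
\[
\xi_n=\hat h_n(\xi_{n+1})\ \text{ for all }n,\qquad\xi_n=t_n^{\cB_n}(\sigma_n^{-1}(\xi))\ \text{ for all large }n.
\]
The two requirements are compatible by \ref{P1}, and a descent is unique if it exists. We need two existence statements.

\begin{enumerate}[label=(\alph*)]
\item \emph{If each $\dom h_n$ includes the ordinals supported by $D_n$, then every ordinal supported by $\cB$ and $\bigcup_nD_n$ has a descent.} Here $D_n$ is arbitrary for $n<n_0$. The map $\hat h_n$ acts pointwise over $\cB_n$, so it introduces no new generators of $\cB_n$. Hence, going down from a large $n$, each $\xi_{n+1}$ is supported by $\cB$ and $D_0\cup\dots\cup D_n$, and is in $\dom\hat h_n$.

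\item \emph{If each $\ran h_n$ includes the ordinals supported by $b_n$, then every ordinal of $Q_{\cB_{n_0}\times\cC_{n_0}}$ supported by $\cB_{n_0}$ and the $b_n$ begins a descent.} Let $Z_{n,m}$ be the invariant set of ordinals of $Q_{\cC_n}$ supported by $b_n,\dots,b_{m-1}$. Then $Z_{n,m}\subseteq\ran h_n\cap Z_{n+1,m}^{E_n}$. By \ref{P2}, $\hat h_n^{-1}$ maps $Z_{n,m}^{\cB_n}$ into $Z_{n+1,m}^{\cB_{n+1}}$. After finitely many steps we reach $Z_{m,m}^{\cB_m}=\ran t_m^{\cB_m}$.
\end{enumerate}

\begin{claim}
Suppose that each $h_n$ is a $k_n$-position, where $k_n\to\infty$. Suppose that $\alpha$ and the entries of $x\in\alpha^\omega$ have descents, and let $x_n$ be the sequence of the $n$th terms. Then $T(\alpha,\varphi,x)$ iff $T(\alpha_n,\varphi,x_n)$.
\end{claim}

\begin{proof}
The right side does not depend on $n$, as the $\hat h_n$ are elementary. We argue by induction on $\alpha$ and then on $\varphi$, for all $n_0$ and all such sequences of positions at once.

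Descents preserve order and fix the countable ordinals, as one sees by taking $n$ large. This handles the atomic formulas other than $T$. An atomic instance of $T$ refers to a smaller level, so the induction hypothesis applies. The connectives are trivial.

Let $\varphi$ be $\exists y\,\psi$. Increasing $n_0$, we may assume that all $k_n\geq1$. If $y$ is a witness in $\cc_\alpha$, extend each $h_n$ to a $(k_n-1)$-position so that, by (a), the entries of $y$ have descents. The old descents do not change. By induction $y_n$ is a witness in $\cc_{\alpha_n}$.

Conversely, let $y'$ be a witness in $\cc_{\alpha_{n_0}}$. Its entries are ordinals of $Q_{\cB_{n_0}\times\cC_{n_0}}$. They are supported by $\cB_{n_0}$ together with one generator $b_n$ of each $E_n$. Extend each $h_n$ to a $(k_n-1)$-position as in (b). Then $y'=y_{n_0}$ for some $y\in\alpha^\omega$, and by induction $y$ is a witness in $\cc_\alpha$.
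\end{proof}

Now take $n_0=0$ and $k_n\to\infty$. For $\cB=\varnothing$, the map $h:\xi\mapsto\xi_0$ is a countable union of finite compositions of coded maps. It involves only countably many generators, so it is coded. For general $\cB$, the map $\xi\mapsto\xi_0$ is $h^\cB$. So the claim gives \ref{P3}, and \ref{P1} is immediate.

For \ref{P2}, note that for large $n$ the map $t_n^{\cB_n}\circ\sigma_n^{-1}$ carries $r^\cG$ to $(r^{\cC_n})^{\cB_n}$. Since $r^{\cC_{m+1}}$ is invariant, $\hat h_m$ carries $(r^{\cC_{m+1}})^{\cB_{m+1}}$ to $(r^{\cC_m})^{\cB_m}$ for each $m<n$.

Thus $h$ is a position. By (a), (b) and induction on $l$, it is an $l$-position whenever all $k_n\geq l$. Take $k_n=k+n$.
\end{proof}

At uncountable cofinality, the map $e$ of lemma \ref{lem:limit} takes the place of the chain.

\begin{lem}\label{lem:uncountable}
Suppose that $\cf\lambda>\omega$, and that $F^\mu\equiv F$ for every successor $\mu<\lambda$. Then $F^\lambda\times F\equiv F$.
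\end{lem}

\begin{proof}
Fix $k$. In $S$, choose fragments $E_\xi=F\mets X_\xi\equiv_kF$ for $\xi<\kappa^{++}$, all of the same size $\kappa^{+m'}\subseteq X_\xi$, with $\langle E_\zeta\mid\zeta<\xi\rangle\in X_\xi$. Lemma \ref{lem:limit} applies in $Q$ and gives elementary maps $e$ and $e_\xi$.

An embedding given by an extender in $V_\kappa^Q$ fixes each $k_{\zeta\eta}$, and is continuous at $\kappa^{++}$. So it sends the directed system to one having the original system as a cofinal part. Hence $e$ is invariant. Similarly, $j_\xi$ fixes $k_{\zeta\eta}$ for $\xi<\zeta<\eta$ by \eqref{eq:absorb}, and therefore
\begin{equation}\label{eq:e}
e^{E_\xi}=e_\xi,\qquad j_\xi\circ e=e.
\end{equation}

For $\lambda'\leq\lambda$ of uncountable cofinality and $b\in S$, define a map from $F^{\lambda'}\times F$ to $F$ by
\[
g_{\lambda',b}:\ i_{F^{\lambda'}}(\zeta)\longmapsto e(\zeta)\qquad(\zeta\in Y_b).
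\]
We show by induction on $l\le k$ that all these maps are $l$-positions.

They are coded, and \ref{P1} and \ref{P2} hold by \eqref{eq:absorb}, applied to $j$ and the product defining $e$. Let $\cB$ be good. Then $e^\cB$ is elementary. The model $Q_{\cB\times F^{\lambda'}}$ is the countably directed limit of the models $Q_{\cB\times F^\mu}$ for successor $\mu<\lambda'$, and the connecting maps are elementary by lemma \ref{lem:good}. So the limit maps are elementary too. This gives \ref{P3}, and completes the case $l=0$.

For the step from $l$ to $l+1$, take a successor $\mu<\lambda'$, an $l$-position $h:F^\mu\to E_\xi$, and $c$ with $Y_b\subseteq Y_c$. Let $\sigma:Q_{F^\mu}\to Q_{F^{\lambda'}}$ be the natural map. We compose three $l$-positions
\[
F^{\lambda'}\times F\longrightarrow F^\mu\times F\longrightarrow E_\xi\times F\longrightarrow F.
\]
The first comes from $g_{\lambda'-\mu,c}$ by lemma \ref{lem:moves}(1), the second from $h$ by lemma \ref{lem:moves}(2), and the third is the identity. If we take their supports large enough, the composition is an $l$-position which includes the map
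\[
\sigma(\zeta)\longmapsto h(e^{F^\mu}(\zeta))=e_\xi(h(\zeta))\qquad(\zeta\in\dom h\cap Y_c^{F^\mu}).
\]
By \ref{P1} and \eqref{eq:e} it extends $g_{\lambda',b}$. Its range includes $e_\xi[\ran h\cap Y_c^{E_\xi}]$.

A small set on the left is supported by a generator $c$ of the last factor and by countably many generators of some $F^\mu$. Since $F^\mu\equiv_kE_0$, we can choose $h$ to cover it.

On the right, consider $Y_d$, where $d$ codes the sequence of the $E_\xi$. For $\zeta\in Y_d$, the least $\xi$ with $\zeta\in\ran e_\xi$ belongs to $Y_d\cap\kappa^{++}$. This set has size at most $\kappa^+$ in $S$. So a single $\xi$ satisfies $Y_d\subseteq\ran e_\xi$. The set $e_\xi^{-1}[Y_d]\subseteq Y_{\langle d,\xi\rangle}$ is $F$-small, and hence $(E_\xi\times F)$-small. So we can choose $h$ and $c$ such that it is included in $\ran h\cap Y_c^{E_\xi}$.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:refl}]
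We show by induction that $F^{\xi+1}\equiv F$ for all $\xi$. If $\xi$ is a successor, then $F^\xi\equiv_kE$ for a fragment $E$, and so $F^{\xi+1}\equiv_kE\times F\equiv F$ by lemma \ref{lem:moves}. If $\cf\xi=\omega$, divide $\xi$ into $\omega$ intervals of successor length and use lemma \ref{lem:omega}. If $\cf\xi>\omega$, use lemma \ref{lem:uncountable}.

Let $\kappa_\xi=i_{F^\xi}(\kappa)$. Suppose that $\xi<\zeta$ are successors or $0$. By lemma \ref{lem:good}, the natural map $Q_{F^\xi}\to Q_{F^\zeta}$ is elementary on ordinals. It is the identity on $\kappa_\xi$ and sends $\kappa_\xi$ to $\kappa_\zeta$. So $\cc_{\kappa_\xi}\prec\cc_{\kappa_\zeta}$. The union of this elementary chain is $\cc$. Finally $\cc_\kappa=\cc^W$, as $W$ is $\omega$-closed.
\end{proof}

\section{GCH in the HOD of the Chang model}\label{sec:gch}

We use the following theorem, which builds on Sargsyan's theory of hod mice \cite{sargsyan}.

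\begin{thm}[Trang \cite{trang}]\label{thm:trang}
Assume $\mathrm{AD}^+$ and $V=L(\power(\R))$, and that no inner model containing the reals satisfies ``$\mathrm{AD}_{\R}$ and $\Theta$ is regular''. Then $\hod\vDash\mathrm{GCH}$.
\end{thm}

\begin{proof}[Proof of the Main Theorem]
The forcing adds no countable sequences, so $V$ and $V[A]$ have the same Chang model. Work in $V[A]$, and write $\Theta=\Theta^{\C}$, $H=\hod^{\C}$ and $D=L(\power(\R))^{\C}$.

(1) The Woodin cardinal gives $0^{\P}$ over $A$. So by lemma \ref{lem:long} there is a long structure. Take one whose critical point $\kappa$ is least. Then $W=S|\kappa$ is an $\omega$-closed model of ZFC, and it satisfies that it is a small weasel. Theorems \ref{thm:iterate} and \ref{thm:hod} apply in $W$. The iteration there does not change $W|\omega_2^W$. By theorem \ref{thm:refl}, the following statements therefore hold of the true $\C_A$:
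\begin{itemize}
\item $H_A$ is the weasel $K'=K^{H_A}$;
\item $T_0^*$ is definable over $K'$ from its extender sequence;
\item every subset of $\omega_1$ in $\C_A$ is in $K'$, and $K'|\omega_2^{K'}$ is the union of the sound mice in $\C_A$ which project to $\omega_1$.
\end{itemize}
In particular $H_A\vDash\mathrm{GCH}$, and $\omega_2^{K'}=\omega_2^{\C_A}=\Theta$.

(2) Clearly $H\subseteq H_A$. Let $f\in H_A$ be a function from an ordinal to the ordinals. It is defined in $\C[A]$ from $A$ and ordinals. For each $\xi$, the set of values which some condition forces on this definition at $\xi$ is a surjective image of $\R$ in $\C$, and so has order type less than $\Theta$. The sequence of these sets is in $H$. Since $\Theta$ is regular in $H_A$, it follows that $H$ and $H_A$ have the same cardinals from $\Theta$ on.

Clearly $\hod^D\subseteq H$. Let $x\in H$ be a bounded subset of $\Theta$. It is a section of $T^*_0$. So it is definable from ordinals over some $K'|\theta$, using only $\in$ and the extender sequence. By condensation $K'|\omega_2^{K'}\prec_{\Sigma_1}K'$, so we may take $\theta<\Theta$.

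The models $D[A]$ and $\C[A]$ have the same subsets of $\omega_1$, as names for these are coded by sets of reals. So by the third statement above, $K'|\theta$ is definable in $D[A]$ from $A$ and $\theta$. Now change countably many values of $A$ to get another generic $A'$. Each of $A,A'$ is rudimentary in the other and a member of $\mathrm{HC}$. So the mice over $A'$ have the same universes and the same extenders as the mice over $A$. Hence the same formula and ordinals define $x$ from $A'$. Every condition is extended by such an $A'$. Therefore $x$ is the set of ordinals which are forced over $D$ to satisfy this formula, and $x\in\hod^D$.

(3) Let $\mu\geq\Theta$ be a cardinal of $H$. Then $\power(\mu)\cap H$ has size $\mu^+$ in $H_A$. By the agreement of cardinals, it has size $\mu^+$ in $H$.

It remains to treat $\mu<\Theta$. We have $D\vDash\mathrm{AD}^+$. Suppose that $D$ had an inner model of $\mathrm{AD}_{\R}$ containing the reals. That model would contain $M_1^\#(\R)$, which is the ultraproduct of the mice $M_1^\#(\sigma)$ by Solovay's measure on the countable sets $\sigma\subseteq\R$. So $\C_A$ would have an inner model containing $A$ with a Woodin cardinal, and hence a long structure of size $\omega_1$. But $(\C_A)^W$ has no long structure, and $(\C_A)^W\prec\C_A$.

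So theorem \ref{thm:trang} applies in $D$, and $\hod^D\vDash\mathrm{GCH}$. Since $\Theta$ is a limit cardinal in $D$, (2) shows that $H$ satisfies GCH below $\Theta$.
\end{proof}

\section{Further generalizations and open questions}

Determinacy was used only below $\Theta$. Clauses (1) and (2) of the Main Theorem, and GCH from $\Theta$ on, need only a long structure over $A$.

Magidor and V\"a\"an\"anen ask in \cite{MV} whether $C^2(\omega)$ satisfies GCH. Our theorem places it inside a canonical model of GCH, but does not answer their question. We do not know whether $C^2(\omega)$, or its variant $C^{2,+}(\omega)$ from \cite{MV}, is equal to $\hod^{\C}$ under large cardinals.

We also leave open the corresponding problem for the model obtained by adding to $\C$ the club filters on the sets $\power_{\omega_1}(\lambda^\omega)$. Our arguments rely on every $\omega$-closed inner model computing the truth predicate correctly, and this need not hold once club filters are added.

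\end{document}
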